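\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\def\RR{{\mathbb R}}\def\CC{{\mathbb C}}\def\ZZ{{\mathbb Z}}
\def\A{{\mathcal A}}\def\B{{\mathcal B}}\def\D{{\mathcal D}}
\def\H{{\mathcal H}}\def\M{{\mathcal M}}\def\N{{\mathcal N}}\def\R{{\mathcal R}}
\def\Ad{\operatorname{Ad}}\def\tr{\operatorname{tr}}\def\Tr{\operatorname{Tr}}
\def\Sh{\operatorname{Sh}}
\def\<{\langle}\def\>{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}
\title{Dynamical Entropy in Conformal QFT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Connes--Narnhofer--Thirring entropy of the vacuum modular group on a local algebra of a conformal net $\A$ with central charge $c$. This entropy is always finite. Our main result is that, if $\A$ is completely rational, it equals $\pi c/6$. Thus the vacuum state on a single local factor determines the central charge, and the dynamical entropy of translations in the KMS state equals the thermodynamic entropy density. The proof uses the geometric KMS state and a representation obtained by cutting a long interval out of the line. We also prove that dynamical entropy and mean entropy coincide for all translation invariant KMS states of short range quantum spin systems, in any dimension and at any positive temperature.
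\end{abstract}

\section{Introduction}

A single local algebra says very little about the Quantum Field Theory it comes from. In a nontrivial chiral conformal theory it is always the injective factor of type III$_1$. Adding the vacuum state does not seem to help. Any two faithful normal states of this factor are approximately unitarily equivalent \cite{CS}, and in every model the vacuum modular Hamiltonian has Lebesgue spectrum of infinite multiplicity on the orthogonal complement of the vacuum. It is then natural to ask whether the vacuum states of different interacting models are conjugate.

Classical ergodic theory separates systems with the same spectrum by their entropy. The quantum counterpart is the dynamical entropy $h_\omega(\alpha)$ of Connes, Narnhofer and Thirring \cite{Con,CNT}. Since the modular group $\sigma^\omega$ is determined by $\omega$, the number $h_\omega(\sigma^\omega_1)$ is a conjugacy invariant of the state, an idea due to Connes.

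The difficulty is to compute it. A basic problem of the subject, going back to \cite{CNT}, is to decide whether the dynamical entropy of space translations in an equilibrium state is the entropy density of thermodynamics. For quasi-free states this follows from the work of St\o rmer and Voiculescu \cite{SV} and of Park and Shin \cite{PS}. For spin systems it was obtained in \cite{CNT} under a clustering assumption, and a variational principle is known \cite{Mor,NS}. In relativistic QFT, Narnhofer \cite{Nar} used nuclearity to bound the corresponding local entropies, see also \cite{PW}. To our knowledge, the dynamical entropy has not been determined for any quantum field theory beyond those built from free fields.

For conformal nets the two questions are the same. Camassa, Longo, Tanimoto and Weiner \cite{CLTW} exploited the fact that a map which is only locally a diffeomorphism still acts on a conformal net. With the exponential map, the vacuum on a half-line becomes a thermal state on the whole line, the \emph{geometric KMS state}, and the modular group becomes the translation group. They proved that a completely rational net has no other KMS state at the same temperature. To do so they used local diffeomorphisms once more, to turn data on the line into representations on the circle, where only finitely many sectors are available. We shall follow this strategy to compute the entropy.

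Let $\A$ be a conformal net with central charge $c$, let $I$ be an interval and let $\omega$ be the vacuum state of $\A(I)$. Our main result is that, if $\A$ is completely rational,
\[
h_\omega(\sigma^\omega_t)=\frac{\pi c}{6}\,|t| .
\]
Hence completely rational nets with different central charges have non-conjugate vacuum states. Equivalently, the KMS state at inverse temperature $\beta$ has dynamical entropy $\pi c/6\beta$ per unit length, the chiral half of the entropy density found in \cite{Aff,BCN}. The upper bound $\pi c|t|/6$ holds for all strongly additive nets, and twice this bound holds for all conformal nets.

The proof has three steps. We first express the entropy through the information on a long interval that can be gained by a measurement in the commutant. We then bound this information from above by combining the entropy sum rule of Wall and of Ceyhan and Faulkner \cite{Wall,CF} with the change of coordinates behind the quantum energy inequalities \cite{Fla,FH}. For the lower bound we remove an interval of length $L$ from the thermal line, join the two ends, and let the rest expand slowly into the vacant space. The joint is made with the square root construction of Longo and Xu \cite{LX04}. This operation lowers the energy by about $\pi cL/6$. As in Szilard's engine, work can be extracted from an equilibrium state only at the price of information, and the finiteness of the set of sectors turns this principle into a proof.

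The central charge is also known to govern the vacuum mutual information in many models \cite{LX18}; see \cite{Xu} for recent work on general nets. Mutual information refers to a pair of algebras, so it is not an invariant of a state on one factor. We use neither these results nor any modularity of characters. We do use the trace class theorem of Henriques and Tener \cite{HT}, to know that certain boundary terms are finite.

The first step does not depend on conformal symmetry in an essential way. In the last section we adapt it to quantum spin systems, where it identifies dynamical and mean entropy for translation invariant KMS states with no clustering or uniqueness assumption.

\section{Preliminaries}

\subsection{Conformal nets}

Hilbert spaces are separable and scalar products are linear in the second variable. A {\bf conformal net} is an isotonous, local family of von Neumann algebras $\A(I)$ on a Hilbert space $\H$, indexed by the open, nonempty, non-dense intervals of $S^1$. It is covariant under a strongly continuous projective representation $U$ of the orientation preserving diffeomorphisms, and $U(g)$ commutes with $\A(I)$ if $g$ is the identity on $I$. The M\"obius group acts with positive conformal Hamiltonian $L_0$ and has a cyclic invariant unit vector $\Omega$, unique up to a phase. We put $\omega=\<\Omega,\cdot\,\Omega\>$ and assume $\dim\H>1$.

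We use freely the Reeh--Schlieder and Bisognano--Wichmann properties, additivity, and Haag duality $\A(I)'=\A(I')$, see \cite{GF}. The {\bf split property} holds by \cite{MTW}: the algebras of two intervals with disjoint closures generate their spatial tensor product. Each $\A(I)$ is the injective III$_1$ factor, so it is generated by an increasing sequence of matrix subalgebras.

By \cite[Theorem B]{HT}, $\Tr e^{-\ell L_0}<\infty$ for all $\ell>0$. If the closure of $I$ lies in $\tilde I$, the trace norm of $\Delta_{\tilde I}^{1/4}\Delta_I^{-1/4}$ equals $\Tr e^{-\ell L_0}$ for some $\ell>0$ depending on the intervals \cite{BDL}. Here $\Delta_I$ is the modular operator of $(\A(I),\Omega)$. Therefore
\begin{equation}\label{nuclear}
\Delta_{\tilde I}^{1/4}\Delta_I^{-1/4}\ \text{ extends to a trace class operator.}
\end{equation}

\subsection{Representations and complete rationality}\label{sectors}

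A {\bf representation} $\rho$ of $\A$ is a consistent family of normal representations of the algebras $\A(I)$ on one Hilbert space. It is {\bf localized} in $I$ if it acts on $\H$ and is the identity on $\A(I')$. Every representation is equivalent to one localized in a given interval. If $g$ is supported in an interval, then
\begin{equation}\label{cov}
\rho(U(g))\rho(y)\rho(U(g))^*=\rho(U(g)yU(g)^*)
\end{equation}
for all local $y$. Indeed this is clear if $y$ belongs to a short interval, and it follows in general by additivity.

The next lemma is a case of \cite[Lemma 1.9]{BDH}.

\begin{lemma}\label{glue}
Let the intervals $I_1,I_2$ cover $S^1$ and let $\rho_j$ be normal representations of $\A(I_j)$ on one Hilbert space. Suppose that they agree on the intervals in $I_1\cap I_2$, and that $\rho_1(\A(J_1))$ commutes with $\rho_2(\A(J_2))$ for disjoint $J_j\subset I_j$. Then they extend to a representation of $\A$.
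\end{lemma}
\begin{proof}
The $\rho_j$ define $\rho$ on all short intervals. Equation \eqref{cov} holds if $g$ and $y$ have short supports, as these are either disjoint or contained in one $I_j$. Given an interval $J$, choose $g_1,\dots,g_n$ with short supports such that $g=g_n\cdots g_1$ maps $J$ into $I_1$. Put $V=\rho(U(g_n))\cdots\rho(U(g_1))$. Then $\Ad V^*\circ\rho_1\circ\Ad U(g)$ is normal on $\A(J)$ and agrees with $\rho$ on all sufficiently short subintervals. Consistency follows by additivity.
\end{proof}

The net is {\bf strongly additive} if $\A(I)=\A(I_1)\vee\A(I_2)$ whenever $I_1,I_2$ arise from $I$ by removing a point. It is {\bf completely rational} if, in addition, its two-interval inclusion has finite index. In this case there are finitely many classes of irreducible representations, all of finite index, and every representation is a direct sum of irreducible ones \cite{KLM}.

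\subsection{The geometric KMS state and the stress-energy tensor}

We identify $S^1$ with $\RR\cup\{\infty\}$, with coordinate $u$. On $\RR_+$ we also use the {\bf thermal coordinate} $x$, given by $u=e^{2\pi x}$. Set
\[
\M=\A(\RR_+),\qquad \M(a,b)=\A(e^{2\pi a},e^{2\pi b}),\qquad -\infty\le a<b\le\infty .
\]
Let $\Delta,J$ be the modular objects of $(\M,\Omega)$, and put $K=-\log\Delta$ and $\tau_t=\Ad e^{itK}$. Then $\tau_t=\sigma^\omega_{-t}$ on $\M$ and $\tau_t\M(a,b)=\M(a+t,b+t)$. The net $\M(a,b)$ with the vector $\Omega$ is the GNS representation of the geometric KMS state at $\beta=1$ \cite[Section 2.8]{CLTW}.

We recall some facts from \cite{CW,FH}. The flow of a smooth real vector field $f$ on $S^1$ is implemented by $e^{itT(f)}$, where $T(f)$ is self-adjoint and $\omega(T(f))=0$. The space $\D$ of smooth vectors for $L_0$ is a core for each $T(f)$ and is invariant under $U$. For $\xi\in\D$ the map $f\mapsto T(f)\xi$ is linear and continuous in the $C^\infty$ topology. The operator $P=T(\partial_u)$ is positive, $K=T(2\pi u\partial_u)$, and the modular Hamiltonian of $\A(u_0,\infty)$ is $K-2\pi u_0P$ on $\D$.

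For a diffeomorphism $g$ with compact support in the $u$-line we have
\begin{equation}\label{schw}
U(g)T(f)U(g)^*=T(g_*f)-\frac{c}{24\pi}\int f(u)\{g,u\}\,du ,
\end{equation}
where $\{g,u\}$ is the Schwarzian derivative and $c$ is the {\bf central charge}. Let $G$ have compact support in the $x$-line, and let the vector field be $F(x)\partial_x$ on $\RR_+$. Since $\{e^{2\pi x},x\}=-2\pi^2$, the formula becomes
\begin{equation}\label{schwx}
U(G)T(F)U(G)^*=T(G_*F)+\int F(x)\Big(\frac{\pi c}{12}\big(G'(x)^2-1\big)-\frac{c}{24\pi}\{G,x\}\Big)dx .
\end{equation}
In the thermal coordinate the two-point function of $T$ is a multiple of $\sinh^{-4}\pi(x-x'-i0)$, whose Fourier transform is $O(1+|k|^3)$. Hence
\begin{equation}\label{variance}
\|T(F)\Omega\|^2\le C\int\big(F^2+(F'')^2\big)\,dx,\qquad F\in C_c^\infty(\RR).
\end{equation}

\subsection{Relative entropy: general remarks}\label{relent}

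All von Neumann algebras whose entropies we consider are injective, hence generated by increasing sequences of finite-dimensional subalgebras. We write $S_\N(\psi|\varphi)$ for Araki's relative entropy of two normal states restricted to $\N$. For density matrices it is $\Tr\psi(\log\psi-\log\varphi)$. It decreases under unital completely positive (u.c.p.) maps and is continuous along increasing sequences of algebras \cite{OP}.

Frenkel's formula \cite{Fre}, in the form given in \cite{HiT}, reads
\[
S_\N(\psi|\varphi)=\int_1^\infty\Big(\frac{\|(\psi-r\varphi)_+\|}{r}+\frac{\|(\varphi-r\psi)_+\|}{r^2}\Big)dr,
\qquad \|\phi_+\|=\sup_{y\in\N,\ 0\le y\le1}\phi(y).
\]
It passes from finite dimensions to our algebras by monotone convergence. If $\psi\le C\varphi$, the first term vanishes for $r\ge C$. So on such pairs, with $C$ fixed, relative entropy is \emph{norm continuous}. It is then also \emph{continuous along decreasing sequences of algebras}, since the suprema converge by weak compactness.

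A {\bf partition} is a finite family $a=(a_i)$ of positive operators with sum $1$. Given a state $\omega$, put $p_i=\omega(a_i)$, discard the indices with $p_i=0$, and let $\Sh(a)=-\sum p_i\log p_i$. If $a$ commutes with $\N$, the {\bf Holevo information} is
\[
\chi_a(\N)=\sum_ip_i\,S_\N(\omega_i|\omega),\qquad \omega_i=p_i^{-1}\omega(a_i\,\cdot\,).
\]
For a u.c.p.\ map $\gamma$ into $\N$ we define $\chi_a(\gamma)$ likewise, composing the states with $\gamma$.

If $\R\cong M_d(\CC)$ commutes with $\N$ and $\tr$ is its normalized trace, the {\bf conditional entropy} in a normal state $\psi$ is
\[
S_\psi(\R|\N)=\log d-S_{\R\otimes\N}\big(\psi\,\big|\tr\otimes\,\psi|_\N\big).
\]
It decreases as $\N$ increases. The conditional expectation property \cite[Theorem 5.15]{OP} gives, for a normal state $\varphi$ of $\N$,
\begin{equation}\label{chain}
S_{\R\otimes\N}(\psi|\tr\otimes\varphi)=\log d-S_\psi(\R|\N)+S_\N(\psi|\varphi).
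\end{equation}
Since $\omega_i\le p_i^{-1}\omega$ and $\psi\le d^2\tr\otimes\,\psi|_\N$, all the continuity properties above apply to $\chi_a(\N)$ and $S_\psi(\R|\N)$. We denote a vector state by its vector when convenient.

\subsection{Dynamical entropy}\label{cnt}

For the moment let $\M$ be any injective von Neumann algebra with a cyclic and separating unit vector $\Omega$. A {\bf channel} is a u.c.p.\ map from a finite-dimensional $C^*$-algebra into $\M$. Finite decompositions of $\omega$ correspond to partitions in $\M'$, so the definition in \cite{CNT} reads
\begin{equation}\label{defH}
H_\omega(\gamma_1,\dots,\gamma_n)=\sup_a\Big(\Sh(a)-\sum_k\Sh(a^{(k)})+\sum_k\chi_{a^{(k)}}(\gamma_k)\Big).
\end{equation}
Here $a=(a_{i_1\dots i_n})$ runs over the partitions in $\M'$ with $n$ indices, and $a^{(k)}$ is its $k$-th marginal. The {\bf dynamical entropy} of an $\omega$-preserving automorphism $\alpha$ is
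\[
h_\omega(\alpha)=\sup_\gamma\lim_n\frac1nH_\omega(\gamma,\alpha\gamma,\dots,\alpha^{n-1}\gamma).
\]
We need the following properties, see \cite{CNT} and \cite[Chapter 3]{NS}.
\begin{itemize}
\item[(a)] $H_\omega$ is symmetric and does not decrease when a channel is added. Thus $h_\omega(\alpha^{-1})=h_\omega(\alpha)$ and $h_\omega(\alpha^m)\le m\,h_\omega(\alpha)$ for $m\geq 1$.
\item[(b)] If all $\gamma_k$ have range in a finite-dimensional subalgebra $\B$, then $H_\omega(\gamma_1,\dots,\gamma_n)\le\sup_a\chi_a(\B)$.
\item[(c)] Given $\varepsilon>0$ and a bound on the dimensions of the domains, there is $\delta>0$, independent of $n$, with the following property. If $\|(\gamma_k-\gamma_k')(y)\Omega\|\le\delta\|y\|$ for all $k$ and $y$, then replacing the $\gamma_k$ by the $\gamma'_k$ changes $H_\omega$ by at most $n\varepsilon$.
\end{itemize}
By Kaplansky's theorem, a channel into the algebra generated by an increasing sequence of unital subalgebras can be approximated, in the sense of (c), by channels into members of the sequence. This applies to partitions too, viewed as channels defined on $\CC^m$.

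\section{The entropy of an interval and the role of the commutant}

We return to a conformal net and $\M=\A(\RR_+)$. The {\bf entropy of an interval} of length $L$ is
\[
H(L)=\sup\{\chi_a(\M(0,L)):\ a\text{ a partition in }\M'\}.
\]
This is a local entropy of the kind considered in \cite{Nar}. It increases with $L$.

If $I_1,I_2$ have disjoint closures, M\"obius covariance shows that the supremum of $\chi_a(\A(I_2))$ over the partitions in $\A(I_1)$ is $H(L)$ for some $L$. Moreover the M\"obius map $u\mapsto(u-e^{2\pi L})/(u-1)$ exchanges $\RR_-$ and $(1,e^{2\pi L})$. So the measurement may as well be made in the interval:
\begin{equation}\label{swap}
H(L)=\sup\{\chi_a(\M'):\ a\text{ a partition in }\M(0,L)\}.
\end{equation}

\begin{lemma}\label{finite}
$H(L)$ is finite for every $L>0$.
\end{lemma}
\begin{proof}
Put $\N=\M(0,L)$ and let $Z$ be the closure of $\Delta^{1/4}\Delta_\N^{-1/4}$. Write a partition in $\M'$ as $(Ja_iJ)$ with $a_i\in\M$, and put $\zeta_i=p_i^{-1/2}\Delta^{1/4}a_i\Omega$. These vectors lie in the natural cone, so $\<\zeta_i,\zeta_j\>\ge0$. Also $\sum_j\<\zeta_i,\zeta_j\>\sqrt{p_j}=\sqrt{p_i}$. By Schur's test their Gram matrix has norm at most $1$, whence $\sum_i\|Z^*\zeta_i\|^2\le\Tr Z^*Z$.

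For $y\in\N$ we have $\omega_i(y)=\<\eta_i,\Delta_\N^{1/4}y\Omega\>$ with $\eta_i=p_i^{-1/2}Z^*\zeta_i$. Thus $\log\|\eta_i\|^2$ is the sandwiched R\'enyi divergence of order two of $\omega_i$ and $\omega$ on $\N$, which dominates the relative entropy \cite{BST}. By Jensen's inequality
\[
\chi_{JaJ}(\N)\le\log\sum_ip_i\|\eta_i\|^2\le\log\Tr Z^*Z ,
\]
and this is finite by \eqref{nuclear}.
\end{proof}

\begin{theorem}\label{density}
For every conformal net the limit of $H(L)/L$ exists in $[0,\infty]$, and for $t\ne0$
\[
h_\omega(\sigma^\omega_t)=|t|\lim_{L\to\infty}\frac{H(L)}{L}.
\]
\end{theorem}
\begin{proof}
By (a) it suffices to consider $\tau_t$ with $t>0$. By (c) we may compute its entropy with channels $\gamma$ into some $\M(-r,r)$. The channels $\gamma,\dots,\tau_t^{n-1}\gamma$ have range in $\M(-r,r+nt)$. Approximating them by channels into finite-dimensional subalgebras of this factor, we get from (b) and (c)
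\[
H_\omega(\gamma,\dots,\tau_t^{n-1}\gamma)\le H(2r+nt).
\]
Hence $h_\omega(\tau_t)\le t\liminf H(L)/L$.

Conversely, let $a$ be a partition in $\M(0,L)$ and let $m$ be the least integer with $mt\ge L+1$. The partitions $\tau_{kmt}(a)$, $0\le k<n$, commute by locality. We use the product of the partitions $J\tau_{kmt}(a)J$ in \eqref{defH}.

The sum of the marginal Shannon entropies, minus the joint one, is the sum over $k$ of the classical mutual information between the $k$-th outcome and the earlier ones. After a translation, the earlier outcomes come from a partition in $\M(-\infty,0)$ and the $k$-th from a partition in $\M(1,\infty)$. These two intervals have disjoint closures in $S^1$. By monotonicity and Lemma \ref{finite}, each mutual information is bounded by a constant $C_0$ depending only on $\A$. So for every channel $\gamma$
\[
H_\omega(\gamma,\tau_{mt}\gamma,\dots,\tau_{mt}^{n-1}\gamma)\ge n\big(\chi_{JaJ}(\gamma)-C_0\big).
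\]
The supremum of $\chi_{JaJ}(\gamma)$ over $\gamma$ is $\chi_{JaJ}(\M)=\chi_a(\M')$. By (a) and \eqref{swap} we obtain $m\,h_\omega(\tau_t)\ge H(L)-C_0$. Thus $h_\omega(\tau_t)\ge t\limsup H(L)/L$.
\end{proof}

\section{Computation of the entropy}

\subsection{Upper bounds for general conformal nets}

We first bound, in terms of energy, the change of a conditional entropy when an endpoint moves. Let $\R=M_d(\CC)$ act on the first factor of $\CC^d\otimes\H$. For a unit vector $\xi$ in this space put
\[
s_\xi(u)=S_\xi(\R|\A(u,\infty)).
\]

\begin{lemma}\label{speed}
If $\xi\in\CC^d\otimes\D$ and $u_1<u_2$, then
\[
s_\xi(u_2)-s_\xi(u_1)\le2\pi(u_2-u_1)\<\xi,P\xi\>.
\]
\end{lemma}
\begin{proof}
Consider the vectors $y\Omega\in\D$ with $y\in\A(-\infty,u_1)$. They form a dense subspace, as one sees by smearing local operators over the M\"obius group. This subspace is invariant under $e^{-itP}$ for $t\ge0$, so it is a core for $P$. Both sides of the inequality are continuous in the graph norm of $P$. We may therefore assume that $\xi$ has components $y_1\Omega,\dots,y_d\Omega$ of this form.

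Put $\N_j=\A(u_j,\infty)$ and let $\tilde\N_j=M_{2d}(\CC)\otimes\N_j$ act on $L^2(M_{2d}(\CC))\otimes\H$, the space of $2d\times 2d$ matrices with entries in $\H$. The vector $\tilde\Omega=(2d)^{-1/2}1\otimes\Omega$ is cyclic and separating for $\tilde\N_j$ and induces $\tr\otimes\omega$.

Let $Y$ be the $d\times d$ matrix with first column $(y_k)$ and all other entries zero. For $\delta>0$ let $\xi_\delta$ be the normalization of the matrix of vectors
\[
\begin{pmatrix}Y&\delta1\\ \delta1&0\end{pmatrix}\Omega .
\]
Any block matrix of this shape is invertible, so $\xi_\delta=y'\tilde\Omega$ with $y'$ invertible in $\tilde\N_1'$. Hence $\xi_\delta$ is cyclic and separating for both $\tilde\N_j$, and on these algebras its state is dominated by a multiple of $\tr\otimes\omega$. Lemma \ref{sumrule} applies to both. Subtracting the two sum rules and using $\tilde\N_1'\subset\tilde\N_2'$, we find
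\[
S_{\tilde\N_1}(\xi_\delta|\tilde\Omega)-S_{\tilde\N_2}(\xi_\delta|\tilde\Omega)\le2\pi(u_2-u_1)\<\xi_\delta,P\xi_\delta\>.
\]
By \eqref{chain} and $\N_2\subset\N_1$, the left side is at least
\[
S_{\xi_\delta}(M_{2d}(\CC)|\N_2)-S_{\xi_\delta}(M_{2d}(\CC)|\N_1).
\]
Conditional entropy is unchanged by the embedding $\CC^d\subset\CC^{2d}$, so the claim follows as $\delta\to0$.
\end{proof}

The left side of this inequality is insensitive to a change of coordinate, while the right side is not. Optimizing the coordinate produces the central charge.

\begin{proposition}\label{cmi}
If $\R\subset\M'$ is a matrix subalgebra and $0<u_1<u_2$, then
\[
S_\omega(\R|\A(u_2,\infty))-S_\omega(\R|\A(u_1,\infty))\le\frac c6\log\frac{u_2}{u_1}.
\]
\end{proposition}
\begin{proof}
We work in the coordinate $u$. Take a real $w\in C_c^\infty(\RR_+)$ with $w=1$ on $[u_1,u_2]$, and a nonnegative $b\in C_c^\infty(\RR_-)$ with integral $1$. For $\varepsilon>0$ define a compactly supported diffeomorphism $g$ by
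\[
g'=\frac{\varepsilon}{\varepsilon+w^2}+\lambda_\varepsilon b,\qquad\lambda_\varepsilon=\int\frac{w^2}{\varepsilon+w^2}\,du .
\]
Put $f_\varepsilon=\varepsilon/g'=w^2+\varepsilon(1+\lambda_\varepsilon b)^{-1}$. Applying \eqref{schw} to $g^{-1}$ and integrating by parts gives
\[
\varepsilon\,U(g)^*PU(g)=T(f_\varepsilon)+\frac{c}{12\pi}\int\big((\sqrt{f_\varepsilon})'\big)^2du .
\]
The numbers $\lambda_\varepsilon$ are bounded. So $f_\varepsilon\to w^2$ as smooth vector fields on $S^1$, and the last integral is at most $\int (w')^2du+O(\varepsilon)$.

Let $\xi\in\CC^d\otimes\D$. We apply Lemma \ref{speed} to $U(g)\xi$ and the points $g(u_1),g(u_2)$, whose distance is at most $\varepsilon(u_2-u_1)$. As $\varepsilon\to0$ we get
\begin{equation}\label{local}
s_\xi(u_2)-s_\xi(u_1)\le2\pi(u_2-u_1)\Big(\<\xi,T(w^2)\xi\>+\frac{c}{12\pi}\int(w')^2du\Big).
\end{equation}
Since $\D$ is a core, this extends to all unit vectors in the domain of $1\otimes T(w^2)$.

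Now let $e_{jk}$ be matrix units of $\R\subset\M'$, and let $\xi$ have components $e_{11}\Omega,\dots,e_{1d}\Omega$. Its state on $M_d(\CC)\otimes\M$ is the state $\omega$ on $\R\vee\M$. As $T(w^2)$ is affiliated with $\M$, the vector $\xi$ is in its domain and $\<\xi,T(w^2)\xi\>=0$. The infimum of $\int(w')^2du$ over the allowed $w$ is $1/u_1$. Thus \eqref{local} gives the bound $\frac c6(u_2-u_1)/u_1$. Summing it over finer and finer subdivisions of $[u_1,u_2]$ proves the statement.
\end{proof}

\begin{theorem}\label{upper}
For every conformal net, $H(L)\le\frac{\pi c}{3}L+O(1)$. If the net is strongly additive, $H(L)\le\frac{\pi c}{6}L+O(1)$.
\end{theorem}
\begin{proof}
Let $\R_n$ be an increasing sequence of matrix subalgebras generating $\M'$, and let $a$ be a partition in one of them. For $0<u_1<u_2$ put $\B_j=\A(u_j,\infty)$. For large $n$, write the identity of Lemma \ref{measure} for $(\R_n,\B_2)$ and for $(\R_n,\B_1)$, and subtract. Each difference $S_{\xi_i}(\R_n|\B_2)-S_{\xi_i}(\R_n|\B_1)$ is nonnegative, so Proposition \ref{cmi} gives
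\[
\big[\chi_a(\B_1)-\chi_a(\B_2)\big]+\big[\chi_a((\R_n\vee\B_2)')-\chi_a((\R_n\vee\B_1)')\big]\le\frac c6\log\frac{u_2}{u_1}.
\]
The second bracket is nonnegative and can always be dropped. If $\A$ is strongly additive, $(\R_n\vee\B_j)'$ decreases to $\A(0,u_j)$, and we obtain
\begin{equation}\label{twosided}
\big[\chi_a(\A(u_1,\infty))-\chi_a(\A(u_2,\infty))\big]+\big[\chi_a(\A(0,u_2))-\chi_a(\A(0,u_1))\big]\le\frac c6\log\frac{u_2}{u_1}.
\end{equation}
By norm continuity these inequalities extend to all partitions in $\M'$.

We transport \eqref{twosided} by the M\"obius map sending $0,u_1,u_2,\infty$ to the points with thermal coordinates $-1,0,L,L+1$. Invariance of the cross ratio fixes $u_2/u_1$ and gives
\[
u_2/u_1\le e^{2\pi L}(1-e^{-2\pi})^{-2}.
\]
For every partition $a$ in $\M'\subset\M(-1,L+1)'$ we therefore have
\[
\big[\chi_a(\M(0,L+1))-\chi_a(\M(L,L+1))\big]+\big[\chi_a(\M(-1,L))-\chi_a(\M(-1,0))\big]\le\frac{\pi c}3L+C ,
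\]
with $C$ independent of $a$ and $L$. Each bracket is at least $\chi_a(\M(0,L))-H(1)$, and $H(1)<\infty$. This proves the second claim. Without strong additivity we keep only the first bracket.
\end{proof}

\subsection{Completely rational nets}

From now on $\A$ is completely rational, and we put $s=\pi c/6$. Intervals are written in the thermal coordinate. Let $I=(-1,2)$, and let $I_0$ be the complement of $[0,1]$ in $S^1$.

\subsubsection{Cutting out an interval}

The first lemma provides the joint. It is the twisted representation of \cite{LX04}, restricted to one tensor factor.

\begin{lemma}\label{joint}
There is a normal unital homomorphism $\lambda:\M(I)\to\M(I)\otimes\M(I)$ such that $\lambda(y)=y\otimes1$ for $y\in\M(-1,0)$ and $\lambda(y)=1\otimes y$ for $y\in\M(1,2)$.
\end{lemma}
\begin{proof}
Consider the double covering $z\mapsto z^2$ of $S^1$. A lift of an interval is the restriction of a diffeomorphism of $S^1$. It thus induces an isomorphism of local algebras, which does not depend on the chosen diffeomorphism.

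The two lifts of $I_0$ have disjoint closures. By the split property they define a normal representation of $\A(I_0)\otimes\A(I_0)$ on $\H$. This algebra is a type III factor, so a unitary $V:\H\to\H\otimes\H$ carries this representation to the defining one.

Take the lift of $I$ whose part over $(-1,0)$ lies in the first lift of $I_0$. Its part over $(1,2)$ then lies in the second. Let $\lambda$ be the corresponding isomorphism followed by $\Ad V$. The two formulas hold by construction. Both lifts of $I'$ are disjoint from the chosen lift of $I$, so the range of $\lambda$ commutes with $\A(I')\otimes\A(I')$. By Haag duality it lies in $\M(I)\otimes\M(I)$.
\end{proof}

For $L\ge4$ the split property gives a normal homomorphism
\[
m_L:\M(I)\otimes\M(I)\to\M(-1,L+2),\qquad m_L(y\otimes z)=y\,\tau_L(z).
\]

\begin{lemma}\label{product}
$\|\omega\circ m_L-\omega\otimes\omega\|\to0$ as $L\to\infty$.
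\end{lemma}
\begin{proof}
The algebra $\bigcap_L\M(L,\infty)$ is central in $\M$, hence trivial. So the subalgebras $\M(I)\otimes\M(L-1,\infty)$ of $\M(I)\otimes\M(3,\infty)\cong\M(I)\vee\M(3,\infty)$ decrease to $\M(I)\otimes1$. The normal functional $\omega-\omega\otimes\omega$ vanishes on this intersection. By weak compactness of the unit balls, the norms of its restrictions tend to zero. Finally, $\omega\circ\tau_L=\omega$.
\end{proof}

Fix a smooth function $\kappa$ equal to $1$ near $(-\infty,0]$ and to $0$ near $[1,\infty)$. For large $L$ choose a compactly supported diffeomorphism $G=G_L$ of the $x$-line such that
\[
G(x)=x\quad(x\le0),\qquad G(x)=x+L\,\kappa\Big(\frac{x-2}{L^2}\Big)\quad(x\ge1).
\]
Its values on $(0,1)$ will play no role.

The map $\Ad U(G)^*\circ m_L\circ\lambda$ is a normal endomorphism of $\M(I)$, and it is the identity on $\M(-1,0)$ and on $\M(1,2)$. We glue it to the identity representation of $\A(I_0)$ by Lemma \ref{glue}. The commutation hypothesis holds by strong additivity, because a subinterval of $I_0$ splits into pieces in $I$ and in $I'$. We obtain a representation $\theta^0_L$ localized in $(0,1)$. The representation $\theta_L=\Ad U(G)\circ\theta_L^0$ satisfies
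\begin{equation}\label{theta}
\theta_L=m_L\circ\lambda\ \text{ on }\M(I),\qquad \theta_L=\Ad U(G)\ \text{ on }\A(I_0).
\end{equation}

Fix, independently of $L$, representatives $\rho_1,\dots,\rho_N$ of the irreducible sectors, localized in $(0,1)$. By Haag duality, the isometries which decompose $\theta_L^0$ into copies of the $\rho_\mu$ belong to $\M(0,1)$. Multiplying them by $U(G)$ we get countably many isometries $v_i\in\M$ with
\begin{equation}\label{decomp}
\theta_L=\sum_iv_i\,\rho_{\mu(i)}(\cdot)\,v_i^*,\qquad e_i:=v_iv_i^*\in\M(0,L+1),\qquad\sum_ie_i=1 .
\end{equation}
The projections $e_i$ will be our measurement.

\subsubsection{The energy of the new representation}

As $\rho_\mu$ has finite index, there is a faithful normal conditional expectation $E_\mu:\M\to\rho_\mu(\M)$. Put $\psi_\mu=\omega\circ\rho_\mu^{-1}\circ E_\mu$, and let $\Delta_\mu$ be the spatial derivative of $\psi_\mu$ with respect to $\omega|_{\M'}$. Then
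\begin{equation}\label{half}
\|\Delta_\mu^{1/2}y\Omega\|^2=\psi_\mu(yy^*)\le\|y\|^2,\qquad y\in\M .
\end{equation}
We define the self-adjoint operator
\[
K_L=-\sum_iv_i\log\Delta_{\mu(i)}\,v_i^* .
\]
Longo \cite{Lon} showed that $-\log\Delta_\mu$ is, up to a constant, the generator of dilations in the sector $\rho_\mu$. We only need a weak form of this, which is included in the next proof.

\begin{proposition}\label{lln}
As $L\to\infty$, the spectral measure of $K_L/L$ in the vector $\Omega$ converges weakly to the point mass at $-s$.
\end{proposition}
\begin{proof}
Choose a real $f\in C_c^\infty(I)$ with $f=1$ on $[-\frac12,\frac32]$, and put $W_t=e^{-itT(f)}e^{itK}$. For small $|t|$ this unitary implements a diffeomorphism which is the identity on $(0,1)$, so $W_t\in\A(I_0)$. For a representation $\rho$ define
\[
U_\rho(t)=\rho(e^{itT(f)})\,\rho(W_t).
\]
By \eqref{cov}, $U_\rho(t)$ implements $\tau_t$ in the representation $\rho$.

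By Takesaki's theorem, $\Delta_\mu^{-it}$ implements $\tau_t$ in the representation $\rho_\mu$ on $\M$. It does so on $\M'$ too, where $\rho_\mu$ is the identity. By strong additivity and irreducibility, $\rho_\mu(\M)\vee\M'=B(\H)$. Hence $U_{\rho_\mu}(t)=\zeta_\mu(t)\Delta_\mu^{-it}$ with a continuous phase $\zeta_\mu$ and $\zeta_\mu(0)=1$. There are finitely many sectors, so \eqref{decomp} gives
\begin{equation}\label{uniform}
\sup_L\big\|U_{\theta_L}(t)-e^{itK_L}\big\|\le\max_\mu|\zeta_\mu(t)-1|\longrightarrow0\qquad(t\to0).
\end{equation}

By \eqref{theta} we have
\[
U_{\theta_L}(t)=m_L\lambda(e^{itT(f)})\cdot U(G)W_tU(G)^* .
\]
Lemma \ref{product} and the normality of $\lambda$ show that, for fixed $t$,
\begin{equation}\label{seam}
\big\|m_L\lambda(e^{i(t/L)T(f)})\Omega-\Omega\big\|\longrightarrow0\qquad(L\to\infty).
\end{equation}

We turn to the second factor. On $\D$ we have $\frac d{dt}W_t=iW_tT(F_t)$, where $T(F_t)=K-T(f(\cdot+t))$. Thus $F_t(x)=1-f(x+t)$. For small $|t|$ this function vanishes on $[0,1]$ and equals $1$ outside $I$. So only the region $x\ge2$ contributes to the integral in \eqref{schwx}. There
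\[
\int_2^\infty(G'-1)\,dx=-L,\qquad\int_2^\infty(G'-1)^2dx=O(1),\qquad\int_2^\infty|\{G,x\}|\,dx=O(1).
\]
The scalar in \eqref{schwx} is therefore $\frac{\pi c}{12}(-2L)+O(1)=-sL+O(1)$.

The function $G_*F_t-1$ is supported in $[-1,L^2+2]$. On $[-1,L+2]$ it is bounded with its first two derivatives, uniformly in $L$; on $[0,L+1]$ it is just $-1$. On $[L+2,L^2+2]$ it is $O(1/L)$ with its first two derivatives. Since $K\Omega=0$, the bound \eqref{variance} gives $\|T(G_*F_t)\Omega\|=O(\sqrt L)$. Altogether
\[
\big\|\big(U(G)T(F_t)U(G)^*+sL\big)\Omega\big\|\le C\sqrt L
\]
uniformly for small $|t|$. Differentiating $e^{isLt}U(G)W_tU(G)^*\Omega$ and integrating back, we find
\[
\big\|U(G)W_tU(G)^*\Omega-e^{-isLt}\Omega\big\|\le C|t|\sqrt L .
\]
Replace $t$ by $t/L$ and use \eqref{uniform} and \eqref{seam}. We get $e^{itK_L/L}\Omega\to e^{-ist}\Omega$ for every real $t$, and L\'evy's continuity theorem concludes the proof.
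\end{proof}

\subsubsection{Proof of the entropy formula}

\begin{proposition}\label{lower}
$\liminf_{L\to\infty}H(L)/L\ge s$.
\end{proposition}
\begin{proof}
Fix $0<s'<s$ and put $E=s'L$. Let $p_i=\omega(e_i)>0$ and $\xi_i=p_i^{-1/2}v_i^*\Omega$. Since $v_i\in\M$, the state of $\xi_i$ on $\M'$ is $\omega_i=p_i^{-1}\omega(e_i\,\cdot\,)$.

Let $Q_i$ be the spectral projection of $\Delta_{\mu(i)}$ for $[e^E,\infty)$, and put $\delta_i=\|(1-Q_i)\xi_i\|$. The number $\delta^2=\sum_ip_i\delta_i^2$ is the probability that $K_L>-E$ in the vector $\Omega$. By Proposition \ref{lln} it tends to zero.

For $y\in\M$, the bound \eqref{half} gives
\[
|\<Q_i\xi_i,y\Omega\>|=\big|\big\<\Delta_{\mu(i)}^{-1/2}Q_i\xi_i,\Delta_{\mu(i)}^{1/2}y\Omega\big\>\big|\le e^{-E/2}\|y\| .
\]
Lemma \ref{test}, with $r=e^E/L^2$, yields projections $q_i\in\M'$ such that
\[
\|(1-q_i)Q_i\xi_i\|^2\le1/L,\qquad\omega(q_i)\le Le^{-E}.
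\]
In particular $\omega_i(q_i)\ge1-2\delta_i^2-2/L$. Restricting the states to the algebra generated by $q_i$, we get for large $L$
\[
S_{\M'}(\omega_i|\omega)\ge-\omega_i(q_i)\log\omega(q_i)-\log2\ge\big(1-2\delta_i^2-2/L\big)(E-\log L)-\log2 .
\]

Finitely many $e_i$, together with the sum of the others, form a partition in $\M(0,L+1)$. Relative entropies are nonnegative, so \eqref{swap} implies
\[
H(L+1)\ge\sum_ip_iS_{\M'}(\omega_i|\omega)\ge\big(1-2\delta^2-2/L\big)(s'L-\log L)-\log2 .
\]
Let $L\to\infty$ and then $s'\to s$.
\end{proof}

\begin{theorem}\label{main}
Let $\A$ be a conformal net with central charge $c$, and let $\omega$ be the vacuum state on the algebra of any interval. Then $h_\omega(\sigma_t^\omega)\le\pi c|t|/3$. If $\A$ is strongly additive, then $h_\omega(\sigma_t^\omega)\le\pi c|t|/6$. If $\A$ is completely rational, then
\[
h_\omega(\sigma_t^\omega)=\frac{\pi c}6\,|t| .
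\]
\end{theorem}
\begin{proof}
By M\"obius covariance we may take the interval $\RR_+$. The identity has entropy zero. For $t\ne0$, combine Theorems \ref{density} and \ref{upper} with Proposition \ref{lower}.
\end{proof}

\subsection{Consequences for vacuum and thermal states}

\begin{corollary}
Let $\A_1,\A_2$ be completely rational nets with central charges $c_1,c_2$ and vacuum states $\omega_1,\omega_2$. Let $\iota:\A_1(I_1)\to\A_2(I_2)$ be a normal unital embedding with $\omega_2\circ\iota=\omega_1$, whose range admits an $\omega_2$-preserving conditional expectation. Then $c_1\le c_2$. In particular, if the two vacuum states are conjugate, then $c_1=c_2$.
\end{corollary}
\begin{proof}
By Takesaki's theorem $\iota$ intertwines the modular groups. Through the expectation, every decomposition of $\omega_1$ extends to a decomposition of $\omega_2$. Hence $h_{\omega_1}(\sigma_1^{\omega_1})\le h_{\omega_2}(\sigma_1^{\omega_2})$, and Theorem \ref{main} applies.
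\end{proof}

The map $\iota$ is not assumed to respect localization in any way. For example, the Virasoro nets with $c<1$ give pairwise non-conjugate states on the injective III$_1$ factor, and so do the nets $SU(2)_k$.

\begin{corollary}
Let $\varphi_\beta$ be the KMS state of a completely rational net for the translations of the line, at inverse temperature $\beta$. On its GNS von Neumann algebra, translation by one unit has dynamical entropy $\pi c/6\beta$.
\end{corollary}
\begin{proof}
By \cite{CLTW}, $\varphi_\beta$ is a dilate of the geometric state. The system in question is thus $(\M,\omega,\tau_{1/\beta})$.
\end{proof}

\begin{rem}
Consider an interval of length $\ell$ in the $u$-line and the exterior of its $\varepsilon$-neighbourhood. For this pair $e^{2\pi L}=(1+\ell/\varepsilon)^2$. In the completely rational case we have therefore shown that the maximal Holevo information is asymptotic to $\frac c6\log(\ell/\varepsilon)$, in agreement with the chiral half of the formula in \cite{HLW}. We do not know whether two completely rational nets with the same central charge can have non-conjugate vacuum states.
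\end{rem}

\section{KMS states for quantum spin systems}

Consider the $C^*$-algebra $\mathfrak A=\bigotimes_{\ZZ^\nu}M_q(\CC)$, with local algebras $\mathfrak A_\Lambda$ and translations $\alpha_z$. Let $\Phi$ be a translation invariant interaction such that $\sum_{X\ni0}e^{r|X|}\|\Phi(X)\|<\infty$ for some $r>0$. For the cubes $\Lambda_n=\{0,\dots,n-1\}^\nu$, the surface energy
\[
W_n=\sum_{X\cap\Lambda_n\ne\emptyset,\ X\not\subset\Lambda_n}\Phi(X)
\]
has norm $o(n^\nu)$.

Let $\omega$ be a translation invariant KMS state at inverse temperature $0<\beta<\infty$. We work in its GNS representation and put $\M=\mathfrak A''$. The GNS vector is separating for $\M$; let $J$ be the modular conjugation. Write $S(\Lambda)$ for the von Neumann entropy of $\omega$ on $\mathfrak A_\Lambda$. The {\bf mean entropy} and the dynamical entropy of translations are
\[
s(\omega)=\lim_n\frac{S(\Lambda_n)}{n^\nu},\qquad h_\omega(\alpha)=\sup_\gamma\lim_n\frac1{n^\nu}H_\omega\big((\alpha_z\gamma)_{z\in\Lambda_n}\big).
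\]

\begin{theorem}
$h_\omega(\alpha)=s(\omega)$.
\end{theorem}
\begin{proof}
The inequality $h_\omega(\alpha)\le s(\omega)$ is known \cite{CNT}. It follows from (b), (c) and $\chi_a(\mathfrak A_\Lambda)\le S(\Lambda)$.

For the converse fix $n$, and put $\R=\mathfrak A_{\Lambda_n}$ and $\B=(\mathfrak A_{\Lambda_n^c})''$. By Araki's Gibbs condition \cite[Section 6.2]{BR}, the normalized perturbation of $\omega$ which removes $W_n$ is a product state on $\R\otimes\B$. The relative entropy of $\omega$ with respect to this state is at most $2\beta\|W_n\|$. Mutual information is the least relative entropy with respect to a product state, so we have the thermal area law
\[
S(\Lambda_n)-S_\omega(\R|\B)\le2\beta\|W_n\| .
\]

Let $a$ consist of minimal projections of $\R$ diagonalizing $\omega|_\R$. In Lemma \ref{measure} the vectors $\xi_i$ are then pure on $\R$, so $S_{\xi_i}(\R|\B)=0$. Since $(\R\vee\B)'=\M'$, the lemma gives
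\[
\chi_{JaJ}(\M)=\chi_a(\M')\ge S_\omega(\R|\B)\ge S(\Lambda_n)-2\beta\|W_n\| .
\]

Tile $\Lambda_{kn}$ by $k^\nu$ translates of $\Lambda_n$. The product of the corresponding translates of $a$ consists of minimal projections of $\mathfrak A_{\Lambda_{kn}}$. Its Shannon entropy is thus at least $S(\Lambda_{kn})$, while each marginal has entropy $S(\Lambda_n)$. We conjugate this partition by $J$ and use it in \eqref{defH}. By (a), for every channel $\gamma$
\[
H_\omega\big((\alpha_z\gamma)_{z\in\Lambda_{kn}}\big)\ge S(\Lambda_{kn})+k^\nu\big(\chi_{JaJ}(\gamma)-S(\Lambda_n)\big).
\]
Divide by $(kn)^\nu$, let $k\to\infty$ and take the supremum over $\gamma$. We obtain
\[
h_\omega(\alpha)\ge s(\omega)-2\beta\|W_n\|/n^\nu ,
\]
and the last term tends to zero as $n\to\infty$.
\end{proof}

\appendix

\section{The sum rule for relative entropy}

The following identity underlies the sum rule of \cite{Wall,CF}. We prove it under the hypotheses needed above.

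\begin{lemma}\label{sumrule}
Let $\Omega$ and $\xi$ be cyclic and separating unit vectors for $\N$, and let $\Delta_\Omega$ be the modular operator of $(\N,\Omega)$. Suppose that $\xi$ is in the domain of $\log\Delta_\Omega$ and that $S_\N(\xi|\Omega)<\infty$. Then $S_{\N'}(\xi|\Omega)<\infty$ and
\[
S_\N(\xi|\Omega)-S_{\N'}(\xi|\Omega)=-\<\xi,\log\Delta_\Omega\,\xi\>.
\]
\end{lemma}
\begin{proof}
Let $u_t\in\N$ and $u_t'\in\N'$ be the Connes cocycles of the state of $\Omega$ with respect to the state of $\xi$ on the two algebras. The modular operator of a vector is the spatial derivative of its state on $\N$ with respect to its state on $\N'$. The chain rule for spatial derivatives \cite{Tak} thus gives $\Delta_\Omega^{it}=u_tu'_{-t}\Delta_\xi^{it}$, and so
\[
\<\xi,u'_{-t}\xi\>=\<u_t\xi,\Delta_\Omega^{it}\xi\>.
\]

Let $X$ and $X'$ be real random variables whose laws are the spectral measures in $\xi$ of minus the logarithms of the relative modular operators for $\N$ and $\N'$. Their characteristic functions are $\<u_t\xi,\xi\>$ and $\<\xi,u'_{-t}\xi\>$, and their means are the two relative entropies. Their negative parts are integrable, because $e^{-X}$ and $e^{-X'}$ have mean $1$.

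Now $(u_t-1)\xi\to0$ and $(\Delta_\Omega^{it}-1)\xi=O(t)$, so the scalar product of these vectors is $o(t)$. As $X$ is integrable, we get
\[
\<\xi,u'_{-t}\xi\>=1+imt+o(t),\qquad m=S_\N(\xi|\Omega)+\<\xi,\log\Delta_\Omega\,\xi\>.
\]
Hence the averages of independent copies of $X'$ converge in law to $m$. By the strong law of large numbers they converge almost surely to the mean of $X'$, which a priori lies in $(-\infty,\infty]$. This mean is therefore $m$.
\end{proof}

\section{Remarks on measurements}

In finite dimensions the next lemma is essentially the identity of Schumacher and Westmoreland \cite{SW}.

\begin{lemma}\label{measure}
Let $\B$ be generated by an increasing sequence of matrix subalgebras, and let $\R$ be a matrix algebra commuting with $\B$. Let $\omega$ be the state of a unit vector $\Omega$, let $a$ be a partition in $\R$, and put $\xi_i=p_i^{-1/2}a_i^{1/2}\Omega$. Then
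\[
S_\omega(\R|\B)=\sum_ip_iS_{\xi_i}(\R|\B)+\chi_a((\R\vee\B)')-\chi_a(\B).
\]
\end{lemma}
\begin{proof}
Suppose first that $\B$ is a matrix algebra. Then $\B^c=(\R\vee\B)'$ is a type I factor, on which every vector state has finite rank. By the Schmidt decomposition, the conditional entropy of a unit vector is its von Neumann entropy on $\B^c$ minus its von Neumann entropy on $\B$. On either of these algebras $\omega$ is the average of the states of the $\xi_i$, and $\chi_a$ is the entropy of the average minus the average of the entropies. This proves the identity.

In general, let the matrix algebras $\B_k$ increase to $\B$. Then $(\R\vee\B_k)'$ decreases to $(\R\vee\B)'$, and every term converges by Section \ref{relent}.
\end{proof}

\begin{lemma}\label{test}
Let $\Omega$ be a cyclic and separating unit vector for $\M$. Let $\eta$ be a vector such that $|\<\eta,y\Omega\>|\le\varepsilon\|y\|$ for all $y\in\M$. Then for every $r>0$ there is a projection $q\in\M'$ with
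\[
\|(1-q)\eta\|^2+r\,\omega(q)\le\varepsilon\sqrt r .
\]
\end{lemma}
\begin{proof}
Let $\psi$ be the functional of $\eta$ on $\M'$, put $\varphi=r\omega|_{\M'}$, and let $q$ be the support of $(\psi-\varphi)_+$. Then
\[
\psi(1-q)+\varphi(q)=\tfrac12\big(\psi(1)+\varphi(1)-\|\psi-\varphi\|\big).
\]
In the natural cone of $(\M',\Omega)$, the functional $\varphi$ is represented by $\sqrt r\,\Omega$, and $\psi$ by $y^*\eta$ for some partial isometry $y\in\M$. The Powers--St\o rmer inequality \cite{Tak} gives $\|y^*\eta-\sqrt r\,\Omega\|^2\le\|\psi-\varphi\|$. So the right side above is at most $\sqrt r\,\<\eta,y\Omega\>\le\varepsilon\sqrt r$.
\end{proof}

\end{document}
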